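\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\W}{\boldsymbol{\mathcal W}}
\newcommand{\F}{\mathcal F}
\newcommand{\AR}{\boldsymbol{AR}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\title{On the algebraization of curvilinear webs of maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an algebraization theorem for webs by curves. Let $\W$ be a curvilinear $d$-web of maximal rank in dimension $n\geq4$, with $d\geq n+2$, whose tangent directions lie on a rational normal curve at every point. Then either $\W$ is induced by a hypersurface of degree $d$ in $\PP^n$ on a family of lines, or it is the web $\W_{0,n+3}$ of forgetful maps on $\mathcal M_{0,n+3}$. The hypothesis on the directions is necessary. For $n\geq6$, we show that it follows from the maximality of the rank under a Zariski open condition of order one. We also prove two conjectures of Pirio: every $(n+2)$-web of maximal rank is induced by a hypersurface, and a $6$-web in dimension three whose ten abelian relations are the exterior products of five relations between $1$-forms is the web of lines of a cubic threefold.
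\end{abstract}

\maketitle

\section{Introduction}
The setting is holomorphic and local: domains are connected and are shrunk whenever this is convenient. We first recall the algebraization problem and what is known about it, then we state our results.

\subsection{Curvilinear webs}
\subsubsection{\bf Webs and their rank.}
A {\bf curvilinear $d$-web} on a domain $U\subset\C^n$, $n\geq 2$, is a family $\W=(\F_1,\dots,\F_d)$ of foliations by curves, any $n$ of which have independent tangent lines at every point. Two webs are {\bf equivalent} if a germ of biholomorphism carries one to the other. The web is {\bf skew} if no two of its foliations span an integrable distribution.

An {\bf abelian relation} (AR) is a tuple $(\omega_i)$ of $(n-1)$-forms with $\sum_i\omega_i=0$, where $\omega_i$ is pulled back from the space of leaves of $\F_i$. One defines $1$-ARs in the same way, with $1$-forms. The {\bf rank} is the dimension of the space $\AR(\W)$ of ARs. Damiano \cite{Da} proved that
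\begin{equation}\label{bound}
\dim\AR(\W)\leq\binom{d-1}{n},
\end{equation}
and $\W$ has {\bf maximal rank} in case of equality. Throughout, we write
\[
d=n+1+k,\qquad k\geq1 .
\]

\subsubsection{\bf Webs of hypersurface type.}
Let $V\subset\PP^n$ be a hypersurface of degree $d$ and $\ell_0$ a line meeting it at $d$ distinct points. A nearby line $\ell$ meets $V$ at points $p_1(\ell),\dots,p_d(\ell)$. Let $Z$ be a germ at $\ell_0$ of an $n$-dimensional submanifold of the grassmannian of lines. For general $Z$, the maps $p_i:Z\to V$ are submersions and their fibers form a curvilinear $d$-web $\W(V,Z)$. By Abel's theorem \cite{G,HP}, the $\binom{d-1}{n}$ independent abelian $(n-1)$-forms of $V$ give ARs, so this web has maximal rank. A web equivalent to some $\W(V,Z)$ is said to be {\bf of hypersurface type}. For $n=2$ these are the classical algebraizable webs. Note that $V$ is algebraic while $Z$ need not be.

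\subsubsection{\bf Other webs of maximal rank.}
The maps $\mathcal M_{0,n+3}\to\mathcal M_{0,n+2}$ which forget one point define a web $\W_{0,n+3}$, equal to Bol's web for $n=2$. It has maximal rank by results of Damiano and Pirio \cite{Da,P1}; see also \cite{P2}. So does the $6$-web of lines on a smooth cubic threefold, as Pirio deduced from \cite{ClG}. Finally, every web formed by families of parallel lines has maximal rank (Lemma \ref{symbol}).

\subsection{Earlier work}
A central problem of web geometry is to decide which webs of maximal rank come from Abel's theorem. In the plane, all of them do for $d=4$, by Lie's theorem \cite{BB}, and there are exceptions for every $d\geq5$ \cite{MPP}. For webs of codimension one with $n\geq3$ and $d\geq 2n$ there is no exception. This is due to Bol for $n=3$. Chern and Griffiths \cite{CG} proved it in all dimensions under a normality hypothesis, which Tr\'epreau removed \cite{T1}. Pirio and Tr\'epreau \cite{PT} treated webs whose codimension divides the dimension.

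For webs by curves, Blaschke and Walberer \cite{BW} algebraized the skew $3$-webs in $\C^3$ with five independent $1$-ARs. Damiano classified the quadrilateral webs \cite{Da}. Dufour and Lehmann \cite{DL} studied the case $d=n+1$, and Lehmann \cite{L} expressed equality in \eqref{bound} as the flatness of a connection. To our knowledge, no algebraization theorem based on equality in \eqref{bound} was available for $n\geq3$. Two are conjectured in \cite[\S6.2 and \S6.4]{P1}.

\subsection{Results}
We call a curvilinear web {\bf normal} if, at every point $x$, its tangent directions lie on a rational normal curve of $\PP(T_xU)$. Webs of hypersurface type are normal. Our main result is that the converse holds in maximal rank, with one exception in each dimension.

\begin{thmA}
Let $n\geq4$ and $d\geq n+2$. A normal curvilinear $d$-web has maximal rank if and only if it is of hypersurface type, or $d=n+3$ and it is equivalent to $\W_{0,n+3}$. These two cases exclude each other.
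\end{thmA}

Both hypotheses are needed. For $n=2$ every web is normal, and for $n=3$ cubic threefolds give further exceptions (\S\ref{examples}). For $n\geq3$ and $d\geq n+3$, a web of parallel lines with general directions has maximal rank and is not normal.

Any $n+2$ points in general position in $\PP^{n-1}$ lie on a rational normal curve. In this case our argument works in every dimension and gives the statement conjectured in \cite[\S6.2]{P1}.

\begin{thmB}
For $n\geq2$, every curvilinear $(n+2)$-web of maximal rank is of hypersurface type.
\end{thmB}

Normality is a closed condition. From dimension six on, it can be replaced by an open condition of order one, which plays the role of skewness in the theorem of Blaschke and Walberer. Let $\mathcal J$ be the smooth irreducible variety of $1$-jets at $0\in\C^n$ of $d$ line fields in general position.

\begin{thmC}
Let $n\geq6$ and $d\geq n+3$. There is a dense Zariski open set $\mathcal U\subset\mathcal J$, invariant under changes of coordinates, with the following properties.
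\begin{enumerate}
\item[{\bf 1.}] A web whose $1$-jet at some point lies in $\mathcal U$ has maximal rank if and only if it is of hypersurface type.
\item[{\bf 2.}] For every $V$ and $\ell_0$ as above, the $1$-jet of $\W(V,Z)$ lies in $\mathcal U$ when the $2$-jet of $Z$ is general.
\end{enumerate}
\end{thmC}

Our last result explains the exceptions in dimension three. On a smooth cubic threefold, the five holomorphic $1$-forms of the Fano surface give $1$-ARs whose exterior products span all the ARs \cite[\S3.1]{P1}. The converse is conjectured in \cite[\S6.4]{P1} for skew linearizable webs. We prove it without these two assumptions.

\begin{thmD}
Let $\W$ be a curvilinear $6$-web in dimension three. Assume that there is a $5$-dimensional space $\Lambda$ of $1$-ARs such that $(\alpha_i)\wedge(\beta_i)\mapsto(\alpha_i\wedge\beta_i)$ maps $\wedge^2\Lambda$ injectively into $\AR(\W)$. Then $\W$ is equivalent to the web of lines of an irreducible cubic hypersurface of $\PP^4$.
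\end{thmD}

\subsection{Plan of the paper}
In \S\ref{S2} we describe the initial forms of ARs. In \S\ref{S3} we write the ARs of a normal web as the solutions of one equation with a spectral parameter, and we define geodesic webs. These are algebraized in \S\ref{S4}, which gives Theorem B. In \S\ref{S5}, the main step, we show that the only non-geodesic case is $\W_{0,n+3}$. Theorems C and D are proved in \S\ref{S6} and \S\ref{S7}. The cases left open are listed in \S\ref{S8}.

\section{\bf Initial forms of abelian relations}\label{S2}
We need a graded form of Damiano's bound, and we include a short proof.

Fix a volume form $\vol$ and a point of $U$, taken as the origin, with local ring $(\OO,\m)$ and tangent space $T$. Let $Y_i$ be a divergence-free generator of $\F_i$, let $v_i=Y_i(0)$, and let $\partial_i$ be the derivation along the constant vector $v_i$. Writing $\omega_i=f_i\,\iota_{Y_i}\vol$, an AR is a tuple of functions $f=(f_i)$ such that
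\[
\textstyle\sum_if_iY_i=0\qquad\text{and}\qquad Y_if_i=0\quad\text{for all }i .
\]
The space $K=\{a\in\C^d\mid\sum a_iv_i=0\}$ has dimension $k+1$, and any $k+1$ coordinates are independent on it. If $f$ vanishes to order $\sigma$ at $0$, its initial form belongs to
\[
\g_\sigma=\big\{F\in\Sym^\sigma T^*\otimes K\ \big|\ \partial_iF_i=0\text{ for all }i\big\}.
\]

\begin{lem}\label{symbol}
One has $\g_\sigma=0$ for $\sigma>k$. For $\sigma\leq k$, an element of $\g_\sigma$ with $k+1-\sigma$ zero components is zero, and $\dim\g_\sigma=(k+1-\sigma)\binom{n-2+\sigma}{\sigma}$.
\end{lem}
\begin{proof}
We prove the assertion on components by induction on $\sigma\leq k+1$. It is clear for $\sigma=0$. Suppose that $F_i=0$ for $i\in I$, with $|I|=k+1-\sigma$. For $j\notin I$, the element $\partial_jF$ of $\g_{\sigma-1}$ has zero components on $I\cup\{j\}$, so it is zero. These $v_j$ span $T$, hence $F=0$. In particular $\g_{k+1}=0$, and the higher $\g_\sigma$ vanish by differentiation.

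Since $F_i\in\Sym^\sigma(T/v_i)^*$, the stated dimension is an upper bound. As $\sum_i\partial_iF_i=0$ for every $K$-valued $F$, the dimension is at least $(k+1)\binom{n-1+\sigma}{n-1}-(k+n)\binom{n-2+\sigma}{n-1}$, which is the same number.
\end{proof}

These dimensions add up to $\binom{k+n}{n}$. This proves \eqref{bound} and shows that parallel webs have maximal rank. It also shows that {\it if $\W$ has maximal rank, then at any point, every nonzero element of $\g_\sigma$ is the initial form of an AR.}

\section{\bf Normal webs}\label{S3}
\subsection{The abelian equation}
A web is normal if and only if there are a frame $X_0,\dots,X_{n-1}$ and everywhere distinct functions $\lambda_1,\dots,\lambda_d$ such that $\F_i$ is generated by $X(\lambda_i)$, where
\[
X(\lambda)=X_0+\lambda X_1+\dots+\lambda^{n-1}X_{n-1}.
\]
Vector fields act on polynomials in $\lambda$ through their coefficients, and a prime denotes the derivative in $\lambda$. Put $P(\lambda)=\prod_i(\lambda-\lambda_i)$. We often use the fact that, if $\deg g\leq d-1$, then $\sum_ig(\lambda_i)/P'(\lambda_i)$ is the coefficient of $\lambda^{d-1}$ in $g$. It shows that the linear relations between the $X(\lambda_i)$ are
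\begin{equation}\label{rel}
\sum_i\frac{f(\lambda_i)}{P'(\lambda_i)}\,X(\lambda_i)=0,\qquad\deg f\leq k .
\end{equation}
Since $K$ determines the $v_i$ up to a linear isomorphism, we recover a classical fact:
\begin{equation}\label{gale}
\begin{minipage}{0.85\textwidth}\it
the $v_i$ lie on a rational normal curve, with parameters $\lambda_i$, if and only if the coordinate forms on $K$ do so in $\PP(K^*)$, with the same parameters.
\end{minipage}
\end{equation}

A polynomial $f\in\OO[\lambda]$ of degree at most $k$ defines an AR when each term of \eqref{rel} is divergence-free. Let
\[
\gamma_i=X(\lambda_i)\cdot\lambda_i,\qquad\delta_i=P'(\lambda_i)\dv\big(X(\lambda_i)/P'(\lambda_i)\big),
\]
and let $\Phi(f)$ be the polynomial of degree less than $d$ such that $\Phi(f)(\lambda_i)=\gamma_if'(\lambda_i)+\delta_if(\lambda_i)$. The map $\Phi$ is $\OO$-linear. The divergence of the $i$-th term of \eqref{rel} is the value of $X(\lambda)f+\Phi(f)$ at $\lambda_i$, divided by $P'(\lambda_i)$. Thus the ARs are the solutions of
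\begin{equation}\label{AE}
X(\lambda)f+\Phi(f)=0,\qquad\deg f\leq k .
\end{equation}
For any $f$ of degree at most $k$ the divergences add up to zero, and $\deg X(\lambda)f\leq d-2$. Hence
\begin{equation}\label{sum}
\textstyle\sum_i\Phi(f)(\lambda_i)/P'(\lambda_i)=0 .
\end{equation}

Choose coordinates $x_0,\dots,x_{n-1}$ with $X_j(0)=\partial/\partial x_j$. Put $X^0(\lambda)=\sum\lambda^j\partial/\partial x_j$ and $w_j=x_{j+1}-\lambda x_j$ for $0\leq j\leq n-2$.

\begin{lem}\label{symbol2}
The polynomials killed by $X^0(\lambda)$ which are homogeneous of degree $\sigma$ in $x$ and of degree at most $m$ in $\lambda$ are the forms of degree $\sigma$ in $w_0,\dots,w_{n-2}$ whose coefficients are polynomials of degree at most $m-\sigma$ in $\lambda$.
\end{lem}
\begin{proof}
The functions $x_0,w_0,\dots,w_{n-2}$ are linear coordinates over $\C[\lambda]$, in which $X^0(\lambda)=\partial/\partial x_0$. If $F=\sum_{j\leq e}\lambda^jF_j(w)$ with $F_e\neq0$, the leading term of $F$ in $\lambda$ is $\lambda^{e+\sigma}F_e(-x_0,\dots,-x_{n-2})$.
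\end{proof}

For $m=k$, this lemma describes $\g_\sigma$ in terms of equation \eqref{AE}.

\subsection{Geodesic webs}
A normal web is {\bf geodesic} at a point if the numbers $\gamma_i$ are the values at the $\lambda_i$ of a polynomial of degree at most $n+1$. This means that the $k-1$ functions
\[
s_j=\sum_i\gamma_i\lambda_i^j/P'(\lambda_i),\qquad0\leq j\leq k-2,
\]
vanish there. The web is geodesic if this holds at every point. As with the path geometries of \cite{CG}, its leaves then belong to one family of paths, with one path in each direction $X(\lambda)$.

This notion is intrinsic. Indeed, the rational normal curve is unique, so one can only rescale $X(\lambda)$ and apply to $\lambda$ a homography depending on $x$. The change $\tilde\lambda=a\lambda+b$ replaces $\gamma_i$ by $a\gamma_i+\lambda_iX(\lambda_i)a+X(\lambda_i)b$. The change $\tilde\lambda=1/\lambda$, $\tilde X=\tilde\lambda^{n-1}X$ replaces it by $-\tilde\lambda_i^{n+1}\gamma_i$. Both preserve the condition.

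\subsection{Examples}\label{examples}
\subsubsection{\bf Webs of hypersurface type are normal and geodesic.}
Take affine coordinates $(\lambda,y)\in\C\times\C^{n-1}$ in which the lines of $Z$ are $y=a+\lambda b$ and $p_i=(\lambda_i,a+\lambda_ib)$. By transversality, $dp_i$ and $da+\lambda_i\,db$ have the same kernel on $TZ$. The maximal minors of $da+\lambda\,db$ form a vector field $X(\lambda)$ of degree at most $n-1$ such that $X(\lambda_i)$ generates $\F_i$. Its coefficients form a frame by general position. Since $\lambda_i$ is constant along $\F_i$, all the $\gamma_i$ vanish.

\subsubsection{\bf The web $\W_{0,n+3}$ is normal and nowhere geodesic.}
Identify $\mathcal M_{0,n+3}$ locally with a submanifold $U\subset\C^{d}$ transverse to the vector fields $L_j=\sum_i\lambda_i^j\,\partial/\partial\lambda_i$, $j=0,1,2$. Write
\[
\sum_i\frac{P(\lambda)}{\lambda-\lambda_i}\,\frac{\partial}{\partial\lambda_i}=X(\lambda)+\sum_{j=0}^2q_j(\lambda)L_j
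\]
with $X(\lambda)$ tangent to $U$. Expansion at $\lambda=\infty$ shows that $\deg X\leq n-1$ and that $q_j$ is monic of degree $d-1-j$. The field $X(\lambda_i)$ generates $\F_i$, and $\gamma_i=P'(\lambda_i)-\sum_j\lambda_i^jq_j(\lambda_i)$. Therefore $s_0=d-3\neq0$.

\subsubsection{\bf The $6$-web of lines of a cubic threefold is normal and not geodesic.}\label{cubicex}
Write the cubic locally as a graph over $\C^3$, with second and third derivatives $g$ and $F_3$. The six directions lie on the conic $g=0$, which is therefore smooth. Let $X(\lambda)$ parametrize it. Then $F_3(X,X,X)=cP$, and $c\neq0$ since only six lines pass through a general point.

The Levi-Civita connection $\nabla$ of $g$ differs from the flat one by $\frac12g^{-1}F_3$. As the leaves are straight, we get at $\lambda=\lambda_i$
\[
g(\nabla_XX,X')+\gamma_i\,g(X',X')=\tfrac12F_3(X,X,X')=\tfrac c6P'(\lambda_i).
\]
The first term has degree at most $4$ because $g(X_2,X_2)=0$, and $g(X',X')$ is a unit independent of $\lambda$. Hence $s_0=c/g(X',X')\neq0$. So this web is not of hypersurface type. For a smooth cubic it is skew \cite[\S3.1]{P1}, so it is not $\W_{0,6}$ either.

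\section{\bf The algebraization of geodesic webs}\label{S4}
When $d=n+2$ every web is normal and geodesic, so Theorem B is a special case of the following result.

\begin{prop}\label{geod}
For $n\geq2$, a geodesic normal web of maximal rank is of hypersurface type.
\end{prop}

We extract $k$-th roots of ARs, and then write down the equation of $V$. The first step is a local variant of the characterization of Veronese varieties by Bompiani and Tr\'epreau \cite{T2}.

\begin{proof}
Let $\Gamma(\lambda)$, of degree at most $n+1$, interpolate the $\gamma_i$. The vector field $\XX=X(\lambda)+\Gamma(\lambda)\partial_\lambda$ on $U\times\C$ is tangent to the graphs $\lambda=\lambda_i(x)$. Hence
\[
\Delta=\dv\XX-\XX P/P
\]
is a polynomial of degree at most $n$, the divergence being taken for $\vol\wedge d\lambda$. The residue of $\dv(f\XX/P)=(\XX f+\Delta f)/P$ at $\lambda_i$ is the divergence of the $i$-th term of \eqref{rel}. Thus, if we put
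\[
R_m=\Big\{f\in\OO[\lambda]\ \Big|\ \deg f\leq m,\quad\XX f+\frac mk\,\Delta f=0\Big\},
\]
then $R_k=\AR(\W)$. Clearly $R_mR_{m'}\subset R_{m+m'}$.

Let $o=(0,\lambda_0)\in U\times\C$ and let $N$ be the $n$-dimensional space of covectors at $o$ which kill $\XX(o)$. The initial form in $x$ of a nonzero $f\in R_m$ is described by Lemma \ref{symbol2}. So $f$, as a function of $(x,\lambda)$, vanishes at $o$ to order at most $m$. Its leading term at $o$ is killed by $\XX(o)$, so it lies in $\Sym N$. Consequently
\begin{equation}\label{Rm}
\dim R_m\leq\binom{m+n}{n}.
\end{equation}
Equality holds for $m=k$. Hence each nonzero $q\in\Sym^kN$ is the leading term of a unique $f_q\in R_k$.

\smallskip
{\it Step 1: $\dim R_1=n+1$.} Let $\xi,\eta\in N$ be independent, with $\xi(\partial_\lambda)\neq0$. Then
\[
f_{\xi^k}\,(f_{\eta^k})^{k-1}=(f_{\xi\eta^{k-1}})^k ,
\]
since the difference lies in $R_{k^2}$ and has order greater than $k^2$ at $o$. The germs $f_{\xi^k}$ and $f_{\eta^k}$ are coprime, as their leading terms are. So $f_{\xi^k}$ is the $k$-th power of a germ with differential $\xi$, whose zero set is a graph $\lambda=\theta(x)$. As $f_{\xi^k}$ has degree at most $k$ in $\lambda$, it equals $c(x)(\lambda-\theta(x))^k$ with $c(0)\neq0$. Then $y=c^{1/k}(\lambda-\theta)$ lies in $R_1$, and its differential at $o$ is a nonzero multiple of $\xi$.

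Such covectors $\xi$ span $N$. Taking $\lambda_0=0$, we get $n$ independent elements of $R_1$ which vanish at $(0,0)$. Taking $\lambda_0=1$, we get one which does not. With \eqref{Rm}, this proves the claim.

\smallskip
{\it Step 2: the hypersurface.} Let $y_0,\dots,y_n$ be a basis of $R_1$, defined on $U$. At any point of $U\times\C$, all the possible leading terms of degree at most one occur in $R_1$. So $\varphi=[y_0:\dots:y_n]$ is a submersion $U\times\C\to\PP^n$, with kernel $\XX$. The monomials of degree $d$ in the $y_j$ are therefore independent, and by \eqref{Rm} they span $R_d$.

The form $\Omega=\sum_j(-1)^jy_j\,dy_0\wedge\dots\wedge\widehat{dy_j}\wedge\dots\wedge dy_n$ can be written $a\,\iota_\XX(\vol\wedge d\lambda)$. The function $a$ is holomorphic, nowhere zero and rational in $\lambda$, so it does not depend on $\lambda$. Since $\Omega/y_0^{n+1}$ is closed,
\[
\frac{\XX a}{a}+\dv\XX+\frac{n+1}{k}\Delta=0,\qquad\text{hence}\qquad\frac{\XX(aP)}{aP}=-\frac dk\,\Delta .
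\]
Thus $aP\in R_d$, that is, $aP=G(y_0,\dots,y_n)$ for a form $G$ of degree $d$. Let $V=\{G=0\}$.

By Lemma \ref{symbol2}, the initial forms in $x$ of the elements of $R_1$ span $\langle1,\lambda,w_0,\dots,w_{n-2}\rangle$. So $\lambda\mapsto\varphi(x,\lambda)$ parametrizes a line $\ell(x)$, and $x\mapsto\ell(x)$ is an immersion. Call its image $Z$. The line $\ell(x)$ meets $V$ at the $d$ distinct points $\varphi(x,\lambda_i(x))$. Since $\XX$ is tangent to the graph of $\lambda_i$, the map $x\mapsto\varphi(x,\lambda_i(x))$ has rank $n-1$ and kernel $X(\lambda_i)$. Therefore $\ell$ carries $\W$ to $\W(V,Z)$.
\end{proof}

\section{\bf Non-geodesic webs and the moduli space $\mathcal M_{0,n+3}$}\label{S5}
\subsection{Pairs of foliations are integrable}
In the geodesic case, the ARs which vanish to order $k$ are spanned by $k$-th powers. In general we compare such an AR with a $k$-th power, and we differentiate the error along two foliations of the web.

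\begin{prop}\label{key}
Let $\W$ be a normal web of maximal rank, with $n\geq4$. At a point where $\W$ is not geodesic, $[X(\lambda_i),X(\lambda_j)]$ lies in the span of $X(\lambda_i)$ and $X(\lambda_j)$, for all $i,j$.
\end{prop}
\begin{proof}
Here $k\geq2$. We take $(i,j)=(1,2)$. After an affine change of $\lambda$ we have $\lambda_1\equiv0$ and $\lambda_2\equiv1$, so $\gamma_1=\gamma_2=0$. Put $\rho=(1-\lambda)\delta_1+\lambda\delta_2$ and
\[
\nabla(\lambda)=X(\lambda)+\rho,\qquad D(\lambda)=X(\lambda)+\rho/k,\qquad A=\nabla(0),\qquad B=\nabla(1).
\]
In this proof, an argument in parentheses is a value of $\lambda$. Equation \eqref{AE} reads $\nabla f+\Psi(f)=0$, where $\Psi(f)=\Phi(f)-\rho f$ vanishes at $\lambda=0$ and at $\lambda=1$. Let $\psi(f)=\Psi(f)'(0)$. For $2\leq j\leq k$, Lagrange's formula gives
\begin{equation}\label{psi}
\psi(\lambda^j)=-P'(0)\sum_{i\neq1}\frac{\Phi(\lambda^j)(\lambda_i)}{\lambda_iP'(\lambda_i)}=-P'(0)\,s_{j-2}.
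\end{equation}
For the last equality, use $\Phi(\lambda^j)(\lambda_i)/\lambda_i=\gamma_i\lambda_i^{j-2}+\Phi(\lambda^{j-1})(\lambda_i)$ and \eqref{sum}.

Lemma \ref{symbol2} has the following consequence, for $h$ of degree at most $k$ in $\lambda$:
\begin{equation}\label{star}
\begin{minipage}{0.85\textwidth}\it
if $h$ and $\nabla h$ lie in $\m^\sigma[\lambda]$, and if $h(\lambda_0)\in\m^{\sigma+1}$ for $k+1-\sigma$ distinct numbers $\lambda_0$, then $h\in\m^{\sigma+1}[\lambda]$.
\end{minipage}
\end{equation}

\smallskip
{\it Step 1: an approximate $k$-th root.} Identify a covector $\xi$ at the origin with the polynomial $\xi(X(t))$, of degree at most $n-1$ in $t$. Let $\pi(t)\neq0$ have degree at most $n-2$ and vanish at $0$ and $1$. This is where $n\geq4$ is used. There are $y_0,y_1\in\m$ such that $y=(1-\lambda)y_0+\lambda y_1$ and $r=Dy$ satisfy
\[
dy=(t-\lambda)\pi(t)\ \text{ at the origin},\qquad r\in\m^2[\lambda],\qquad r(0)=r(1)=0 .
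\]
Indeed, the first condition gives $r\in\m[\lambda]$. The map $X^0(\lambda):\Sym^2T^*\otimes\C[\lambda]_{\leq1}\to T^*\otimes\C[\lambda]_{\leq n}$ is injective by Lemma \ref{symbol2}, hence bijective. So a suitable quadratic part of $y$ gives $r\in\m^2[\lambda]$. Finally we correct $y_0$ and $y_1$ by elements of $\m^3$, by solving linear differential equations along $X(0)$ and $X(1)$.

The initial form of $y^k$ lies in $\g_k$. Since the rank is maximal, there is an AR $f=y^k+u$ with $u\in\m^{k+1}[\lambda]$. Then
\begin{equation}\label{u}
\nabla u=-g-\Psi(u),\qquad\text{where}\quad g=\Psi(y^k)+k\,y^{k-1}r .
\end{equation}
In particular $Au(0)=0$ and $Bu(1)=0$.

Let $\mathfrak a_m=\sum_{2a+b\geq m}(y_0,y_1)^a\m^b$. The covectors $dy_0$ and $dy_1$ kill $X(0)$ and $X(1)$ at the origin, so $A$ and $B$ map $\mathfrak a_m$ into $\mathfrak a_{m-1}$. The coefficients of $g$ lie in $\mathfrak a_{2k}$, and $\mathfrak a_{2m-1}\subset\m^m$. Hence
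\begin{equation}\label{g}
Ag,\ Bg\in\m^k[\lambda],\qquad BA^2g\in\m^{k-1}[\lambda].
\end{equation}

\smallskip
{\it Step 2: derivatives of the error.} By \eqref{u} and \eqref{g}, $\nabla Au=A\nabla u+[\nabla,A]u$ lies in $\m^k[\lambda]$. As $Au(0)=0$, we can apply \eqref{star} with $\sigma=k$. The same holds for $B$, so
\[
Au,\ Bu\in\m^{k+1}[\lambda].
\]
It follows that $EAu$ and $AEu=EAu+[A,E]u$ lie in $\m^k[\lambda]$ for every first order operator $E$. It also follows that $A\Psi(u)\in\m^{k+1}[\lambda]$.

Now let $h=BA^2u\in\m^{k-1}[\lambda]$. Each term of
\[
\nabla h=BA^2\nabla u+[\nabla,B]A^2u+B[\nabla,A]Au+BA[\nabla,A]u
\]
lies in $\m^{k-1}[\lambda]$. Moreover $h(0)=0$ and $h(1)=[B,A]Au(1)+A[B,A]u(1)\in\m^k$. By \eqref{star} with $\sigma=k-1$, we get $h\in\m^k[\lambda]$.

\smallskip
{\it Step 3: the obstruction.} Differentiate \eqref{u} in $\lambda$ at $\lambda=0$ and apply $BA$. Since $Au(0)=0$, this gives
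\[
h'(0)+B\,[A,\nabla'(0)]\,u(0)=-BAg'(0)-BA\psi(u).
\]
By Step 2, applied to $B$ as well as to $A$, we conclude that $BAg'(0)\in\m^k$. Now
\[
g'(0)=\psi(y^k)+k\,y_0^{k-1}r'(0).
\]
Modulo $\m^k$, the image of the second term under $BA$ is a constant multiple of $y_0^{k-1}$, and that of the first term is $k\,\psi\big(y^{k-1}D(1)D(0)y\big)$. As $D(0)y_0=D(1)y_1=0$, we have $D(1)D(0)y=\lambda\,[D(1),D(0)]y_1$. Its value at the origin is $\lambda z$, where $z=dy_1\big([X(1),X(0)]\big)$. Therefore
\[
z\sum_{j=0}^{k-1}\binom{k-1}{j}\psi(\lambda^{j+1})\,y_0^{k-1-j}(y_1-y_0)^j\ \in\ \C\,y_0^{k-1}+\m^k .
\]
The differentials of $y_0$ and $y_1-y_0$ are independent. So, by \eqref{psi}, all the products $zs_0,\dots,zs_{k-2}$ vanish at the origin. The web is not geodesic there, hence $z=0$.

Thus $[X(1),X(0)]$ is killed by $(t-1)\pi(t)$ for every $\pi$. Exchanging the two foliations, it is also killed by $t\pi(t)$. These covectors span all the multiples of $t(t-1)$ of degree at most $n-1$, which form the annihilator of $X(0)$ and $X(1)$.
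\end{proof}

\subsection{The map to the moduli space}
The next statement is close to Damiano's classification of quadrilateral webs \cite{Da}. For normal webs it has a short direct proof.

\begin{prop}\label{quad}
Let $\W$ be a normal web, with $n\geq3$, any two foliations of which span an integrable distribution. Near a point where it is not geodesic, $\W$ is equivalent to $\W_{0,n+3}$.
\end{prop}
\begin{proof}
Consider $\mu=[\lambda_1,\dots,\lambda_d]:U\to\mathcal M_{0,d}$. Let $j,a,b,c,e$ be distinct, and choose a set $J$ of $n-2$ indices which contains $j$ and none of the other four. The $\F_i$, $i\in J$, span a foliation. On the surface of its leaves, $\F_a,\F_b,\F_c,\F_e$ project to four foliations. Their cross-ratio is that of $\lambda_a,\lambda_b,\lambda_c,\lambda_e$, because the projection of a rational normal curve from $n-2$ of its points is an isomorphism onto $\PP^1$. So this cross-ratio is constant along $\F_j$.

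The tangent space of $\mathcal M_{0,d}$ is the quotient of $\C^d$ by the vectors $(q(\lambda_i))_i$ with $\deg q\leq2$. We have just shown that $d\mu(X(\lambda_j))$ is killed by the $j$-th forgetful map, so it equals $m_j$ times the class of the $j$-th basis vector, for some $m_j$. By \eqref{rel}, for every $f$ of degree at most $k$, the numbers $f(\lambda_j)m_j/P'(\lambda_j)$ are the values of a polynomial of degree at most $2$. Taking $f=1$ and $f=\lambda^k$, and using $k+2<d$, we find $m_j=q(\lambda_j)P'(\lambda_j)$ with $\deg q\leq2-k$.

If $q=0$, then $d\mu=0$ at the point. In that case $X_l\lambda_i=q_l(\lambda_i)$ with $\deg q_l\leq2$, so $\gamma_i=\sum_l\lambda_i^lq_l(\lambda_i)$ and the web is geodesic there. Hence $q\neq0$. As $k\geq2$, we get $k=2$, and $q$ is a nonzero constant. So no $m_j$ vanishes and $d\mu$ is surjective. Then $\mu$ is a local biholomorphism, and it carries $\W$ to $\W_{0,n+3}$.
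\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\W$ be normal of maximal rank. If it is geodesic, apply Proposition \ref{geod}. Otherwise apply Propositions \ref{key} and \ref{quad} on the open set where it is not geodesic. The converse was recalled in the Introduction, and the two cases are distinguished in \S\ref{examples}.
\end{proof}

\section{\bf Normality as a consequence of maximal rank}\label{S6}
Here $n\geq6$, $k\geq2$, and $\W$ is not assumed to be normal. We use the notation of \S\ref{S2} and put $\zeta_{ab}=[Y_a,Y_b](0)$. Modulo $v_a$ and $v_b$, this vector depends only on $v_a$, $v_b$ and the $1$-jet of the web. We show that maximal rank imposes quadratic equations on the $\zeta_{ab}$, whose coefficients measure the failure of normality.

\subsection{A quadratic identity}
Fix a set $I$ of $n+3$ indices. Let $K_I\subset K$ be the $3$-dimensional space of relations supported on $I$. For $i\in I$, let $e_i\in K_I^*$ be a nonzero multiple of the $i$-th coordinate, and write $[abc]=\det(e_a,e_b,e_c)$. Let $C(a,b,c,e,p,q)$ be the determinant which vanishes when the six corresponding points of $\PP(K_I^*)$ lie on a conic. Let $\mathcal N_I\subset\mathcal J$ be the locus where all the $e_i$ lie on a conic. By \eqref{gale}, this is the locus where the $v_i$, $i\in I$, lie on a rational normal curve.

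Split $I=J\sqcup S$ with $|S|=5$. As $|J|=n-2\geq4$, we may choose four elements of $J$, say $Q=\{1,2,3,4\}$. Fix also $o\in S$. When $\{a,b,c,e\}=Q$, denote by $z_{ab}^p$ the coordinates of $\zeta_{ab}$ in the basis $(v_p)_{p\in I\setminus\{c,e,o\}}$, and put $z_{ab}^o=0$.

\begin{prop}\label{quadric}
If $\W$ has maximal rank, then
\begin{equation}\label{O}
\sum_{p,q\in S}\Big(N_{12|34}^{pq}\,z_{34}^pz_{12}^q+N_{13|24}^{pq}\,z_{24}^pz_{13}^q+N_{14|23}^{pq}\,z_{23}^pz_{14}^q\Big)=0 .
\end{equation}
The coefficients $N^{pq}$ are rational functions of the $v_i$, which can be taken regular at any given configuration. They vanish on $\mathcal N_I$, and for $p\neq q$ each of them is a unit times $C(1,2,3,4,p,q)$.
\end{prop}
\begin{proof}
Let $L$ be the complement of $I$, so $|L|=k-2$, and let $\partial_L=\prod_{l\in L}\partial_l$.

\smallskip
{\it Step 1: a special AR.} Take coordinates $t_1,t_2$ on the plane $T/\langle v_j\mid j\in J\rangle$, in which $v_i$ has image $c_i(1,\theta_i)$ for $i\notin J$. The polynomials
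\[
F_i=\frac{(t_2-\theta_it_1)^k}{c_i\prod_{l\notin J,\,l\neq i}(\theta_i-\theta_l)},\qquad i\notin J,
\]
satisfy $\sum F_iv_i=0$ in this plane. They extend uniquely to a $K$-valued polynomial $F$ in $t_1,t_2$. Then $F\in\g_k$ and $\partial_jF=0$ for $j\in J$. Let $f$ be an AR with initial form $F$.

Identify $K_I$ with the polynomials of degree at most $2$ in a variable $\theta$, the $p$-th coordinate, for $p\in S$, being the value at $\theta_p$ divided by $c_p\prod_{l\in S\setminus\{p\}}(\theta_p-\theta_l)$. Take for $e_p$ the evaluation at $\theta_p$. Then $\partial_LF$ is a nonzero constant times $(t_2-\theta t_1)^2$. Its Hessian $H$ kills $v_j$ for $j\in J$ and, after rescaling $F$,
\begin{equation}\label{H}
H(v_p,v_q)=c_pc_q(\theta-\theta_p)(\theta-\theta_q),\qquad p,q\in S .
\end{equation}

\smallskip
{\it Step 2: derivatives of order $k+1$.} Let $a\neq b$ be in $Q$. Then $Y_af_i\in\m^k$, so $Y_aEf_i$ and $EY_af_i$ lie in $\m^{k-1}$ for every first order operator $E$. Let $h^{ab}$ be the part of degree $k-1$ of $Y_aY_bf$. Applying $Y_aY_b$ to $\sum f_iY_i=0$ shows that $h^{ab}$ is $K$-valued. Also
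\[
Y_iY_aY_bf_i=[Y_i,Y_a]Y_bf_i+Y_a[Y_i,Y_b]f_i\in\m^{k-1}.
\]
So $h^{ab}\in\g_{k-1}$. Its $b$-th component is zero, and its $a$-th component is the derivative of $F_a$ along $\zeta_{ab}$. For $c\in J\setminus\{a,b\}$, the components $a,b,c$ of $\partial_ch^{ab}\in\g_{k-2}$ vanish, so $\partial_ch^{ab}=0$ by Lemma \ref{symbol}.

The polynomial $\eta^{ab}=\partial_Lh^{ab}$ is a linear map $T\to K_I$. It kills $v_c$ for $c\in J\setminus\{a,b\}$. For $p\in S$, the vector $\eta^{ab}(v_p)$ is killed by $e_b$ and $e_p$, and $e_a$ takes the value $e_aH(\zeta_{ab},v_p)$ on it. Hence
\begin{equation}\label{eta}
e_c\,\eta^{ab}(v_p)=\frac{[cbp]}{[abp]}\;e_aH(\zeta_{ab},v_p).
\end{equation}

\smallskip
{\it Step 3: a relation of order $k+2$.} Let $\alpha$ be a nonvanishing $1$-form which kills the $n-1$ fields $Y_i$, $i\in I\setminus Q$. For $i\in Q\cup L$, put $g_i=\alpha(Y_i)f_i$ and $\nabla_i=Y_i-Y_i\log\alpha(Y_i)$. Then $\sum g_i=0$ and $\nabla_ig_i=0$. For $a\in Q$, take for $e_a$ the $a$-th coordinate times $\alpha(v_a)$, so that $e_1+e_2+e_3+e_4=0$.

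Consider a product of $k+1$ first order operators in which $\nabla_a$ occurs to the left of $\nabla_b$, with $a,b\in Q$. Apply it to $g_i$ and evaluate at $0$. Exchanging two adjacent factors, other than the pair $\nabla_a,\nabla_b$, changes the result by a product of length $k$ which contains $\nabla_a$ or $\nabla_b$. Such a product gives $0$, because $\partial_aF=\partial_bF=0$. The result is therefore the derivative of $\alpha(v_i)h_i^{ab}$ along the other $k-1$ factors. It is zero if one of them is $\nabla_c$ for a third $c\in Q$.

Apply $\big(\prod_{l\in L}\nabla_l\big)\nabla_1\nabla_2\nabla_3\nabla_4$ to $\sum g_i=0$, and in the $i$-th term move $\nabla_i$ to the right. Only commutator terms remain. For $i\in L$, each of them has three factors indexed by $Q$ and gives $0$. The others give
\[
\big(e_3\eta^{12}(\zeta_{34})+e_1\eta^{34}(\zeta_{12})\big)+\big(e_2\eta^{13}(\zeta_{24})+e_1\eta^{24}(\zeta_{13})\big)+\big(e_2\eta^{14}(\zeta_{23})+e_1\eta^{23}(\zeta_{14})\big)=0 .
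\]
By \eqref{eta}, this is \eqref{O} with
\[
N_{12|34}^{pq}=\frac{[32p]}{[12p]}\,e_1H(v_p,v_q)+\frac{[14q]}{[34q]}\,e_3H(v_p,v_q),
\]
and the same formula, with permuted indices, for the two other pairings. By \eqref{H}, up to a nonzero constant,
\[
N_{12|34}^{pq}=\frac{c_pc_q}{[12p][34q]}\cdot\frac{[1pq][32p][34q]+[3pq][14q][12p]}{\theta_q-\theta_p},
\]
where for $p=q$ one takes the limit $\theta_q\to\theta_p$. Write $e_p=(p_1,p_2,p_3)$ and $e_q=(q_1,q_2,q_3)$ in the basis $e_1,e_2,e_3$, in which $e_4=-(1,1,1)$. The last numerator becomes
\[
p_1p_2(q_2q_3-q_1q_3)+p_1p_3(q_1q_2-q_2q_3)+p_2p_3(q_1q_3-q_1q_2),
\]
which is $\pm C(1,2,3,4,p,q)$. On $\mathcal N_I$, the points $e_1,\dots,e_4$ lie on the conic formed by the evaluations. This numerator then vanishes identically in $(\theta_p,\theta_q)$, so $N^{pp}$ vanishes too.
\end{proof}

\subsection{Proof of Theorem C}
We first show that, for webs of hypersurface type, there is much freedom in the brackets.

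\begin{lem}\label{free}
Fix $V$, $\ell_0$, the tangent space $T$ of a web $\W(V,Z)$, and a set of $n+1$ indices. By changing the $2$-jet of $Z$, one can prescribe all the classes $\zeta_{ab}\in T/\langle v_a,v_b\rangle$, for $a<b$ in this set.
\end{lem}
\begin{proof}
Let $\tilde T$ be the tangent space of the grassmannian at $\ell_0$, and $E_a\subset\tilde T$ the kernel of $dp_a$. Then $\tilde T=E_a\oplus E_b$ and $E_a\cap T=\C v_a$. Replace $Z$ by its image under $x\mapsto x+\frac12q(x,x)$, where $q$ is symmetric bilinear with values in $\tilde T$. Pulled back to $Z$, the new foliations are generated by fields $Y_a+M_a(x)+O(|x|^2)$, where $M_a:T\to T$ is linear and $M_a(x)+q(x,v_a)\in E_a$.

So $\zeta_{ab}$ changes by $M_b(v_a)-M_a(v_b)=\epsilon_b-\epsilon_a$, where $\epsilon_a\in E_a$ and $\epsilon_b\in E_b$ are congruent to $q(v_a,v_b)$ modulo $T$. This determines $\epsilon_a$ and $\epsilon_b$ up to multiples of $v_a$ and $v_b$. Every vector of $T$ can be written $\epsilon_b-\epsilon_a$, and it is obtained by taking $q(v_a,v_b)=\epsilon_a$. Finally, for $n+1$ vectors in general position the products $v_av_b$, $a<b$, form a basis of $\Sym^2T$. So the values $q(v_a,v_b)$ can be chosen independently.
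\end{proof}

Let $\mathcal Z\subset\mathcal J$ be the Zariski closure of the set of $1$-jets of webs of maximal rank, and let $\mathcal Z_I$ be the closure of $\mathcal Z\setminus\mathcal N_I$. Define $\mathcal U$ as the set of jets which lie in no $\mathcal Z_I$ and satisfy $\zeta_{12}\notin\langle v_1,v_2\rangle$. It is Zariski open and invariant under changes of coordinates.

Let $\W$ have maximal rank, with $1$-jet in $\mathcal U$ at a point, hence at all nearby points. These jets lie in every $\mathcal N_I$. Since $n+2$ points determine a rational normal curve, $\W$ is normal. It is not $\W_{0,n+3}$, because $\F_1$ and $\F_2$ do not span an integrable distribution. So assertion {\bf 1} follows from Theorem A.

The substance of the theorem is assertion {\bf 2}, which also shows that $\mathcal U$ is not empty. The $2$-jets of $Z$ form an irreducible variety. So it suffices to find, for each $I$, one $Z$ whose jet $j_0\in\mathcal J$ is outside $\mathcal Z_I$; the condition on $\zeta_{12}$ is handled by Lemma \ref{free}.

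Call five elements of $I$ by the names $1,2,3,p,q$, and let $c$ run over the $n-2$ others. The functions $C_c=C(1,2,3,c,p,q)$ cut out $\mathcal N_I$. Their differentials are independent along it, since the $e_c$ can be moved independently off the smooth conic through the five other points. By Lemma \ref{free} for $I\setminus\{p,q\}$, choose $Z$ such that
\[
\zeta_{12}\equiv v_q,\qquad\zeta_{13}\equiv\zeta_{23}\equiv0,\qquad\zeta_{3c}\equiv v_p\quad\text{for all }c .
\]
For each $c$, take $Q=\{1,2,3,c\}$, a set $S$ containing $p$ and $q$, and $o\neq p,q$. Let $O_c$ be the left side of \eqref{O}. It is a rational function on $\mathcal J$, regular at $j_0$, which vanishes on $\mathcal Z$ near $j_0$.

By Proposition \ref{quadric}, all the coefficients $N$ lie in the ideal generated by the $C_{c'}$. The only product of two $z$'s which is nonzero at $j_0$ is $z_{3c}^pz_{12}^q$, and its coefficient is a unit times $C_c$. Hence $O_c=\sum_{c'}M_{cc'}C_{c'}$, with $M(j_0)$ diagonal and invertible. Thus $\mathcal Z\subset\mathcal N_I$ near $j_0$, that is, $j_0\notin\mathcal Z_I$. \qed

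\section{\bf The characterization of the webs by lines on cubic threefolds}\label{S7}
We prove Theorem D. We first attach a line of $\PP^4$ to each leaf, then show that the six lines attached to a point are concurrent, and finally identify the threefold which they sweep out.

\subsection{Six lines in $\PP^4$}
The web has rank $10$, which is maximal. Put $E=\Lambda^*$, so that $\wedge^2E=\AR(\W)^*$. The $i$-th components of the elements of $\Lambda$ define an $E$-valued $1$-form $\varpi_i$, pulled back from the space of leaves of $\F_i$, and
\begin{equation}\label{varpi}
\textstyle\sum_i\varpi_i=0,\qquad\sum_i\varpi_i\wedge\varpi_i=0 .
\end{equation}
Write $\frac12\varpi_i\wedge\varpi_i=\kappa_i\,\iota_{Y_i}\vol$. Then $\kappa_i(x)\in\wedge^2E$ is the evaluation $f\mapsto f_i(x)$. By \S\ref{S2}, the six points $\kappa_i(x)$ span a plane $\Pi(x)\subset\PP(\wedge^2E)$, and no three are collinear. As $x$ varies in any open set, they span $\wedge^2E$. In particular $\varpi_i$ has rank two. Its image is a line $L_i(x)\subset\PP(E)=\PP^4$, constant along $\F_i$, with Pl\"ucker point $\kappa_i(x)$.

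Suppose that a linear map $\phi$ on $T$ satisfies $\phi(v_i)=t_i\kappa_i$ for all $i$. From $\sum\kappa_i\otimes v_i=0$ we get $\sum t_i\,\kappa_i\otimes\kappa_i=0$. Any five of these squares are independent. Hence
\begin{equation}\label{dagger}
\text{\it such maps $\phi$ form a space of dimension at most one, and a nonzero one is injective.}
\end{equation}

The grassmannian is cut out by quadrics. So either it meets $\Pi(x)$ in a smooth conic, or it contains $\Pi(x)$. Accordingly, the six lines belong to one ruling of a smooth quadric surface, or they lie in a plane, or they pass through a point and lie in a hyperplane. We may assume that the same case occurs on all of $U$.

\begin{lem}
The six lines pass through a point $\xi(x)$, and $\xi:U\to\PP^4$ is generically an immersion.
\end{lem}
\begin{proof}
Suppose that the lines belong to a ruling. At a given point, $\varpi_i=(1,\lambda_i)\otimes(\phi_i,\psi_i)$ in a subspace $\C^2\otimes\C^2$ of $E$, where $\phi_i,\psi_i$ are independent covectors which kill $v_i$. By \eqref{gale}, $v_i$ is proportional to $X(\lambda_i)$ for a quadratic polynomial $X(\lambda)$. The first relation \eqref{varpi} gives $\phi_i=\phi(\lambda_i)/P'(\lambda_i)$ with $\deg\phi\leq3$. The polynomial $\phi(\lambda)(X(\lambda))$ has degree at most $5$ and six roots, so it is zero. The same holds for $\psi$. Hence $\phi\wedge\psi=D(\lambda)\,\iota_{X(\lambda)}\vol$ with $\deg D\leq4$. The second relation \eqref{varpi} reads
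\[
\textstyle\sum_i\lambda_i^j\,D(\lambda_i)/P'(\lambda_i)^2=0,\qquad0\leq j\leq4 .
\]
So $D(\lambda_i)=cP'(\lambda_i)$ with $c\neq0$. But then $6c=\sum D(\lambda_i)/P'(\lambda_i)=0$, a contradiction.

Suppose that the lines lie in a plane $\PP(E_3(x))$. For $\alpha\in\Lambda$ vanishing on $E_3(0)$, the derivative at $0$ of $\alpha|_{E_3(x)}$ is a map $\phi_\alpha:T\to E_3(0)^*\simeq\wedge^2E_3(0)$. Since $L_i$ is constant along $\F_i$, the vector $\phi_\alpha(v_i)$ is a multiple of $\kappa_i$. These $\alpha$ form a $2$-dimensional space, so by \eqref{dagger} we have $\phi_\alpha=0$ for some $\alpha\neq0$. This $1$-AR vanishes to order two at $0$. Then $\alpha\wedge\Lambda$ is a $4$-dimensional space of ARs which vanish to order two. This contradicts $\dim\g_2=3$ and $\g_\sigma=0$ for $\sigma>2$.

So the lines pass through a point $\xi(x)$, and $d\xi(v_i)$ is tangent to $L_i$. Applying \eqref{dagger} to $\xi\wedge d\xi$, we see that $d\xi$ is zero or injective at each point. The map $\xi$ is not constant, since the $\kappa_i(x)$ span $\wedge^2E$.
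\end{proof}

We now identify $U$ with a germ of hypersurface of $\PP^4$, on which the leaves are pieces of the lines $L_i$. It is not contained in a hyperplane. Its second fundamental form is thus nonzero at a general point. It vanishes on the six directions, so it defines a smooth conic $\{F_2=0\}\subset\PP(T)$.

\subsection{The degree of the threefold}
For algebraic threefolds with six lines through a general point, see \cite{MP}. We need a local statement.

\begin{lem}
A nonzero cubic form vanishes on $U$.
\end{lem}
\begin{proof}
Let $G$ be a polynomial of degree at most $3$ on an affine chart, and let $G_m$ be the initial form of $G|_U$, of degree $m$. Parametrize $U$ by $(t,w)\mapsto a(w)+tb(w)$, the leaves of $\F_i$ being given by $w$ constant. Then $G|_U$ has degree at most $3$ in $t$. So the plane curve $G_m=0$ has multiplicity at least $m-3$ at each of the six points $[v_i]$.

For $m\leq3$ this is no condition, and for $m=4$ it leaves $9$ dimensions. For $m\geq5$, we use B\'ezout's theorem to divide by $F_2$ repeatedly. We find that $G_5$ is $F_2$ times a cubic through the six points, that $G_6$ is a multiple of $F_2^3$, and that $m\geq7$ is impossible. The restrictions $G|_U$ therefore span a space of dimension at most $1+3+6+10+9+4+1=34$, whereas there are $35$ independent cubic forms.
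\end{proof}

\begin{lem}
The germ $U$ is not contained in a quadric.
\end{lem}
\begin{proof}
Such a quadric would be smooth, since $F_2$ is nondegenerate. Parametrize it by $\hat x=(1,x,g(x,x))$, where $g$ is a constant nondegenerate form on $\C^3$. Let $X(\lambda)$, with constant coefficients, parametrize the null cone of $g$. The foliations are generated by fields $W_i=X(\lambda_i)$, with $W_i\lambda_i=0$ and $W_i(W_i\hat x)=0$.

Write $\varpi_i=a_i\,\hat x+b_i\,W_i\hat x$, where $a_i,b_i$ are $1$-forms which kill $W_i$. The invariance of $\varpi_i$ under $W_i$ gives $a_i=-\iota_{W_i}db_i$. The first relation \eqref{varpi} gives $\sum a_i=0$ and $\sum b_i\otimes W_i=0$. By \eqref{rel}, $P'(\lambda_i)b_i=B(W_i,\cdot)$ for a bilinear form $B$. The quartic $B(X(\lambda),X(\lambda))$ has six roots, so $B=\beta+\varepsilon g$, with $\beta$ a $2$-form and $\varepsilon$ a function.

Put $b_i\wedge db_i=\nu_i\vol$. Then $b_i\wedge a_i=\nu_i\,\iota_{W_i}\vol$, so $\nu_i\neq0$. The second relation \eqref{varpi} reads $\sum\nu_iW_i\otimes W_i=0$, whence $\nu_i=c/P'(\lambda_i)$ with $c\neq0$. Setting $\tau_i=g(W_i,\cdot)$, we obtain
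\[
6c\,\vol=\sum_i\iota_{W_i}\beta\wedge db_i+\varepsilon\sum_i\tau_i\wedge db_i .
\]
The first sum equals $\beta\wedge\sum a_i=0$. Since $\sum\tau_i\wedge b_i=0$, the second sum equals
\[
\textstyle\sum_id\tau_i\wedge b_i=\sum_id\lambda_i\wedge g(X'(\lambda_i),\cdot)\wedge b_i .
\]
Each term is a product of three $1$-forms which kill $W_i$, so it vanishes. Thus $c=0$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem D]
By the last two lemmas, $U$ is open in an irreducible cubic. The lines of this cubic through a general point are cut out on the conic $F_2=0$ by a plane cubic. So either they are the six lines of the web, or they fill the conic. In the second case, every point of the conic is the direction of a local foliation by lines. The count made above, applied to polynomials of degree at most $2$, then gives $1+3+6+3+1=14<15$. So $U$ would lie on a quadric, which is excluded.
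\end{proof}

\begin{rem}
It is also suggested in \cite[\S6.4]{P1} that every skew linearizable $6$-web of maximal rank comes from a cubic threefold. This is not so. Let $Z$ be a general linear complex of lines in $\PP^3$, a quadric threefold, and let $V$ be a general sextic surface. The leaves of $\W(V,Z)$ are pencils, that is, lines of $Z$, so a projection linearizes this web. With the notation above,
\[
[W_i,W_j]=(W_i\lambda_j)X'(\lambda_j)-(W_j\lambda_i)X'(\lambda_i).
\]
At a given point, $W_i\lambda_j$ can be changed at will by moving the tangent plane of $V$ at $p_j$, so the web is skew. It has maximal rank and is geodesic. By \S\ref{cubicex}, it does not come from a cubic.
\end{rem}

\section{\bf Additional problems}\label{S8}
Two cases are needed to complete the classification of the curvilinear webs of maximal rank with $n\geq3$ and $d\geq n+2$. We do not settle them.
\begin{itemize}
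\item For $n=3$, is every normal web of maximal rank either of hypersurface type or the web of a cubic threefold? Proposition \ref{geod} reduces the question to non-geodesic webs.
\item Which webs of maximal rank are not normal? For $n\geq6$, their $1$-jets must satisfy the nontrivial equations \eqref{O}. Do any two foliations of such a web span an integrable distribution?
\end{itemize}

\begin{thebibliography}{MPP}
\bibitem[P2]{P2} L. Pirio. {\it On Euler's abelian relation of the web induced by the forgetful maps on the moduli space $\mathcal M_{0,n+3}$: the case when $n$ is even}. arXiv:2610.28956.
\end{thebibliography}

\end{document}
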